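\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\qfrak}{\mathfrak{q}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Nm}{\operatorname{Nm}}

\begin{document}
\title{The DPRM property for finitely generated rings and global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

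\begin{abstract}
A ring has the DPRM property if all its listable sets are Diophantine. We determine the finitely generated commutative rings with this property. An infinite one has it exactly when its space of non-maximal primes is connected and its nilradical is killed by a positive integer. In particular, every finitely generated domain has the DPRM property, which answers a question of Pasten. We also prove the DPRM property for all global function fields, with no restriction on the genus or the constant field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The DPRM property}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat}, the Diophantine subsets of $\Z^n$ are exactly the listable ones. A structure is said to have the \emph{DPRM property} if its positive existentially (p.e.) definable sets admit the same description. Pasten characterized this property in terms of interpretations.

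\begin{theorem}[{\cite[Theorem 4.10]{Pas}}]\label{ThmPas}
An infinite uniquely listable structure in which $\ne$ is listable has the DPRM property if and only if it is p.e.\ bi-interpretable with the semi-ring $\N$.
\end{theorem}

This does not tell us whether a given ring has the property. Pasten raises the problem of deciding this for finitely generated structures, and in \cite[Section 5.7]{Pas} he asks whether every infinite finitely generated domain qualifies. We solve the problem for commutative rings.

\subsection{Known results}
The DPRM property was proved for $\Z[t]$ by Denef \cite{Den}, for polynomial rings over totally real rings of integers by Zahidi \cite{Zah}, and by Demeyer for $\F_q[t]$ \cite{Dem07} and for polynomials in one variable over recursive subrings of number fields \cite{Dem10}. Miller and Shlapentokh \cite{MS} treated rings of $S$-integers in function fields of curves over number fields. The case of rings of integers follows from the work of Koymans--Pagano \cite{KP} and Alp\"oge--Bhargava--Ho--Shnidman \cite{ABHS}. We know of no earlier proof even for $\F_p[x,y]$.

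The first infinite finitely generated fields with the property were found in 2026. They are $\Q$ (see \cite{BB1} and the references there), the totally real number fields \cite{BB2}, the global function fields with $q\equiv3\bmod4$ constants (Pasten--Vidaux \cite{PV}), and the rational function fields $\F_q(t)$ (Fehm \cite{Feh}, relying on a companion paper).

\subsection{Finitely generated rings}
Let $\Spec^\circ A\subseteq\Spec A$ be the subspace of non-maximal primes.

\begin{theorem}[Classification]\label{ThmRings}
Let $A$ be an infinite finitely generated commutative ring with nilradical $N$, with constant symbols for a set of generators. The following are equivalent:
\begin{itemize}
\item[(i)] $A$ has the DPRM property.
\item[(ii)] $A$ is p.e.\ bi-interpretable with $\N$.
\item[(iii)] $A$ is bi-interpretable with $\N$.
\item[(iv)] $\Spec^\circ A$ is connected, and $dN=0$ for some integer $d\ge1$.
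\end{itemize}
\end{theorem}

The equivalence of (iii) and (iv) is due to Aschenbrenner, Kh\'elif, Naziazeno and Scanlon \cite{AKNS}. What we prove is that (iv) implies (i). So for these rings the words ``positive existential'' can be deleted from the criterion of Theorem \ref{ThmPas}, and the criterion becomes purely algebraic. For example, $\Z[x,y]/(xy)$ and $\F_p[x,y]/(y^2)$ have the DPRM property, while $\Z[x]/(x^2)$ and $\Z[x]/(x^2-1)$ do not. The main case is the answer to Pasten's question.

\begin{theorem}\label{ThmDomains}
Every finitely generated integral domain has the DPRM property.
\end{theorem}

\subsection{Global function fields}
We also remove the restrictions in \cite{PV} and \cite{Feh}. The proof does not rely on the theorems of those papers.

\begin{theorem}\label{ThmGlobal}
Every global function field has the DPRM property.
\end{theorem}

We do not settle the case of arbitrary finitely generated fields; see Section \ref{SecFinal}.

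\subsection{Methods}
We follow Denef's plan: confine an element to a finite set that depends on a code, and then single it out by a congruence. The difficulty lies in the first step.

For domains of characteristic $p$ we use logarithmic differential forms. They have bounded poles, and a dimension count shows that every element divides the numerator of one with a standard denominator. In characteristic zero we combine unit equations with Pfister forms and higher Hasse principles. This use of Pfister forms comes from work of Pop and Dittmann--Pop \cite{DP}. The passage from domains to rings follows the outline of \cite{AKNS}.

For global function fields, the strategy of bounding heights by restricting the zeros of a function to those of $t^q-t$ is in \cite{PV,Feh}, and our Chebotarev argument is that of \cite{PV}. Those papers use the finiteness of Tate--Shafarevich groups. We use instead explicit points on one family of Artin--Schreier curves, in the spirit of \cite{Ulm,PU}, together with quaternion algebras. This works in all characteristics at once.

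\section{Notation and basic facts}

\subsection{Listable and Diophantine sets}
Rings are commutative with $1$. A finitely generated ring or field is viewed in the language of arithmetic with constants for generators. It is uniquely listable \cite[Corollary 3.34]{Pas} and its equality is decidable. Thus the words \emph{listable} and \emph{computable} are unambiguous, and homomorphisms between such structures are computable. \emph{Diophantine} means p.e.\ definable; allowing parameters makes no difference. Diophantine sets are listable.

A partial function is Diophantine if its graph is. A relation involving quotients of $A$ is Diophantine over $A$ if its pull-back to $A$ is. Ideals are finitely generated, so a Diophantine subset of $(A/I)^n$ is Diophantine over $A$. We use the following known results.
\begin{itemize}
\item[(K1)] The rings $\Z$ and $\F_q[t]$ have the DPRM property \cite{DPR,Mat,Dem07}.
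\item[(K2)] $\Z$ is Diophantine in the ring of integers of every number field \cite{KP,ABHS}.
\item[(K3)] The valuation rings of a global field are Diophantine. In a global field of characteristic $p$, so is the relation $y\in\{x^{p^j}:j\ge0\}$. See \cite[Chapters 4 and 8]{Shl} and \cite{ES}.
\item[(K4)] If $A$ is a finitely generated domain, then $A\setminus\{0\}$ is Diophantine \cite{MB}. Hence Diophantine conditions over the fraction field can be used in Diophantine definitions over $A$.
\end{itemize}

\subsection{Transference}
The next lemma is a form of Denef's principle; compare \cite[Theorem 4.8]{Pas}.

\begin{lemma}[Transference]\label{LemmaTransfer}
Let $A$ and $B$ be finitely generated rings or fields, where $B$ has the DPRM property. Then $A$ has the DPRM property in each of the following cases:
\begin{itemize}
\item[(i)] $B$ is a Diophantine subring of $A$ or a quotient of $A$, and there is a surjective partial function $B^e\dashrightarrow A$ which is Diophantine over $A$.
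\item[(ii)] $A\subseteq B$ and $B$ is a finite $A$-module.
\end{itemize}
\end{lemma}
\begin{proof}
Let $X\subseteq A^n$ be listable. In case (i), the preimage of $X$ in $B^{en}$ is listable. It is therefore Diophantine over $B$, hence over $A$, and so is its image $X$. In case (ii), $X$ is Diophantine over $B$, and a finite presentation of the $A$-module $B$ turns equations over $B$ into equations over $A$.
\end{proof}

\section{Global function fields}\label{SecGlobal}

Let $K$ be a global function field of characteristic $p$. By Lemma \ref{LemmaTransfer}(ii) we may enlarge $K$. So we assume that $K$ is Galois over $F=k(t)$, where $k$ is the constant field of $K$, and that $\kappa=\#k$ is a square. Degrees are taken over $k$, and $h(x)$ is the degree of the divisor of poles of $x\in K$. Let $S$ be the finite set of places that are poles of $t$ or are ramified over $F$.

\subsection{Arithmetic}
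We represent $n\in\N$ by $t^{\kappa^n}$. Relations between integers and elements of $K$ are called Diophantine if they become so in this representation. The following is standard.

\begin{lemma}\label{LemmaArith}
Listable subsets of $\N^r$ are Diophantine, and so is the function $(x,n)\mapsto x^{\kappa^n}$.
\end{lemma}
\begin{proof}
Fix a zero $v$ of $t$. By (K3), the map $v:\Ocal_v\setminus\{0\}\to\N$ is a p.e.\ interpretation of $(\N;0,1,+,|_p)$, where $n\,|_p\,n'$ means $n'=p^jn$ for some $j\ge0$. Multiplication is p.e.\ definable in this structure \cite{Phe}. Hence every listable condition on the values $v(z_1),\dots,v(z_r)$ is Diophantine. Applying this to elements $z_i=t^{p^{j_i}}$ gives the first claim.

Put $u=t^{\kappa^n}$. If $v(z)=v(t)$, then $z^{\kappa^n}$ is the only element of the form $z^{p^j}$ with value $v(u)$. Every $x\in K$ can be written as $(z_1-t)/(z_2-t)$ with $v(z_1)=v(z_2)=v(t)$, and then $x^{\kappa^n}=(z_1^{\kappa^n}-u)/(z_2^{\kappa^n}-u)$.
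\end{proof}

\subsection{A height bound}
For $G\in K^\times$ consider the affine curve
\begin{equation}\label{EqnCurve}
Z^2+1=\bigl(2+G(Y^p-Y)\bigr)Z .
\end{equation}
Let $\Sigma(G,f)$ say that \eqref{EqnCurve} has a solution in commuting square matrices $Y,Z$ of size $p-1$ over $K$ such that
\[
f\in G^i\det(Z)K^{\times p}\quad\text{for some }0\le i<p.
\]
This relation is Diophantine.

\begin{proposition}\label{PropSigma}
Let $q=\kappa^s$ with $s\ge1$, and let $G=t^q-t$.
\begin{itemize}
\item[(i)] If $\Sigma(G,f)$ holds, then $p\mid v(f)$ at every place $v$ with $v(G)=0$.
\item[(ii)] If all finite zeros and poles of $f\in F^\times$ lie in $\F_q$, then $\Sigma(G,f)$ holds.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Take a composition series of the $K[Y,Z]$-module $K^{p-1}$. It expresses $\det Z$ as a product of norms $\Nm_{L/K}(z)$, where $(y,z)$ is a point of \eqref{EqnCurve} over a finite extension $L/K$. Let $w$ be a normalized valuation of $L$ above $v$. We have $z+z^{-1}-2=G(y^p-y)$, so if $w(z)\ne0$ then $-|w(z)|=p\,w(y)$. Thus $p\mid w(z)$ for all $w$ above $v$, and $p\mid v(\Nm_{L/K}z)$.

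(ii) Let $C^\circ$ be the curve \eqref{EqnCurve} over $F$. It is the Artin--Schreier cover $Y^p-Y=(Z-2+Z^{-1})/G$ of the punctured $Z$-line, with simple poles at $0$ and $\infty$. So its smooth completion $C$ has genus $p-1$, and $C\setminus C^\circ$ consists of two rational points $P_0,P_\infty$. The function $Z/(GY^p)$ takes the value $1$ at $P_\infty$, and $ZGY^p$ takes the value $1$ at $P_0$.

For a divisor $D=\sum n_PP$ on $C^\circ$ put $\nu(D)=\prod_P\Nm_{F(P)/F}(Z(P))^{n_P}$. For $g\in F(C)^\times$, the tame symbols of $(Z,g)$ at $P_0$ and $P_\infty$ lie in $G^\Z F^{\times p}$, by the last sentence of the previous paragraph. By Weil reciprocity, $\nu$ therefore maps principal divisors of $C^\circ$ into $G^\Z F^{\times p}$.

Let $\pi$ be a monic irreducible factor of $G$, with root $\beta\in\F_q$. Put $x=t-\beta$, so that $G=x^q-x$, and set
\[
z=x^{1-q},\qquad y=-\bigl(x^{-1}+x^{-p}+\dots+x^{-q/p}\bigr).
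\]
Then $z+z^{-1}-2=G^2/x^{q+1}=G(y^p-y)$. So $(y,z)$ is a point of $C^\circ$ over $F(\beta)$. The sum of its conjugates is a divisor with $\nu$-value $\pi^{1-q}\in\pi F^{\times p}$. Since constants are $p$-th powers, we get a divisor $D$ with $f\in\nu(D)F^{\times p}$.

By Riemann--Roch, $D+(p-1-\deg D)P_\infty$ is equivalent on $C$ to an effective divisor. Its restriction $D'$ to $C^\circ$ has degree at most $p-1$, and $f\in\nu(D')G^\Z F^{\times p}$. Adding copies of the point $(0,1)$, we may assume $\deg D'=p-1$. If $D'=\sum n'_PP$, multiplication by $Y$ and $Z$ on $\bigoplus_PF(P)^{n'_P}$ gives the required matrices.
\end{proof}

\begin{corollary}\label{CoroHt}
There is a Diophantine relation $\Ht(x,n)$ on $K\times\N$ which implies $h(x)\le n$, and which every $x\in F$ satisfies for all large $n$.
\end{corollary}
\begin{proof}
Let $f=x^p+t$. Since $df=dt\ne0$, each zero $v$ of $f$ has $v(f)\le v(dt)+1$. In particular the zeros outside $S$ are simple. If $\Sigma(t^q-t,f)$ holds, these are zeros of $t^q-t$ by Proposition \ref{PropSigma}(i). Hence $h(x)\le h(f)+h(t)\le cq$ for an integer $c$ depending only on $K$ and $t$. Let $\Ht(x,n)$ say that $\Sigma(t^{\kappa^s}-t,x^p+t)$ holds for some $s\ge1$ with $c\kappa^s\le n$, and apply Proposition \ref{PropSigma}(ii).
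\end{proof}

\subsection{Integrality at places of a given degree}
For $b(1+4a)\ne0$ let $\Delta(a,b)$ be the ramification set of the quaternion algebra with generators $i,j$ and relations $i^2-i=a$, $j^2=b$, $ij+ji=j$. It contains every place $v$ such that $v(b)=1$, $v(a)\ge0$, and $X^2-X-a$ is irreducible modulo $v$. Put $\Ocal_{a,b}=\bigcap_{v\in\Delta(a,b)}\Ocal_v$. The relation $z\in\Ocal_{a,b}$ is Diophantine in $(z,a,b)$; see \cite[Proposition 2.9]{Dit} and \cite{Daa}.

\begin{lemma}\label{LemmaInt}
There is a Diophantine relation $\Int(z,d)$, for $z\in K$ and $d\ge1$, which holds whenever $z\in k[t]$, and which implies $v(z)\ge0$ for every place $v\notin S$ such that $d/\deg v$ is an odd integer.
\end{lemma}
\begin{proof}
Put $b=t^{\kappa^d}-t$. For $v$ as in the statement we have $v(b)=1$, and we regard the residue field as a subfield of $\F_{\kappa^d}$. We give a list of elements $a$, of bounded length, such that each such $v$ lies in one of the sets $\Delta(a,b)$.

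If $d$ is odd, take one $a\in k$ with $X^2-X-a$ irreducible over $k$. If $d$ is even, put $Q=\kappa^{d/2}$. Let $t_1,\dots,t_r$ be fixed non-constant generators of the integral closure of $k[t]$ in $K$, and take the elements $a_i$ given by
\[
1+4a_i=t_i^Q-t_i\quad(p\ne2),\qquad a_i=t_i^{Q+2}/(t_i^Q+t_i)^3\quad(p=2).
\]
The residue field of $v$ is not contained in $\F_Q$, so some residue $\gamma=t_i(v)$ lies in $\F_{Q^2}\setminus\F_Q$. If $p\ne2$, then $\delta=\gamma^Q-\gamma$ satisfies $\delta^{Q-1}=-1$. As $Q\equiv1\bmod4$, we get $\delta^{(Q^2-1)/2}=-1$, so $\delta$ is not a square in $\F_{Q^2}$. If $p=2$, put $\theta=\gamma^Q+\gamma$. The trace of $a_i(v)$ from $\F_{Q^2}$ to $\F_Q$ is $c=\gamma^{Q+1}/\theta^2$. The polynomial $X^2+X+c$ has the root $\gamma/\theta\notin\F_Q$, so $c$ has trace $1$ over $\F_2$. In both cases $X^2-X-a_i(v)$ is irreducible over $\F_{Q^2}$, and $v\in\Delta(a_i,b)$.

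Let $\Int(z,d)$ say that, for some $n$, we have $z\in\Ocal_{a,b}+t^{\kappa^n}\Ocal_{a,b}$ for every $a$ in the list. This is Diophantine by Lemma \ref{LemmaArith}. The fractional ideal that appears is defined by the conditions $v(z)\ge\min\{0,\kappa^nv(t)\}$ for $v\in\Delta(a,b)$, and both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{ThmGlobal}}
\emph{Step 1: $F$ is Diophantine in $K$.} By Chebotarev's theorem there is $s_0$ such that, for all $s\ge s_0$, every $\tau\in\operatorname{Gal}(K/F)$ is the Frobenius of a place $v\notin S$ lying over a place of $F$ of degree $s$. Let $\mathcal D$ be the Diophantine set of $x\in K$ such that, for some $n$ and some $s>\max\{2n,s_0\}$,
\[
\Ht(x,n)\quad\text{and}\quad\Int\left(\frac{x^{\kappa^s}-x}{t^{\kappa^s}-t},\,js\right)\ \text{ for }j=1,\dots,[K:F].
\]
Then $k[t]\subseteq\mathcal D$. Let $x\in\mathcal D$, and take $\tau$ and $v$ as above. Since $\deg v=s\cdot\operatorname{ord}(\tau)$, we have $v(x^{\kappa^s}-x)>0$. So $x$ is integral at $v$ and $\tau x\equiv x^{\kappa^s}\equiv x$ modulo $v$. As $h(\tau x-x)\le2n<\deg v$, this forces $\tau x=x$. Thus $\mathcal D\subseteq F$, and $F$ is the set of quotients of elements of $\mathcal D$.

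\emph{Step 2: $k[t]$ is Diophantine in $F$.} We now apply the preceding lemmas with $K=F$. We claim that $x\in k[t]$ if and only if there are $w\in F$ and positive integers $n,n',s,s',d$ satisfying the following, where $Q=\kappa^s$, $Q'=\kappa^{s'}$ and $H=t^{Q'}-t^Q-t$:
\begin{itemize}
\item[(a)] $\Ht(x,n)$ and $\Ht(w,n')$ hold, and $n!$ divides $s$;
\item[(b)] $d>Qn+n'$, and $H$ has an irreducible factor of degree $d$ over $k$;
\item[(c)] $\Int((x^{Q'}-w)/H,d)$, $\Int(w,2s)$ and $\Int(x,1)$ hold.
\end{itemize}
Condition (b) is a decidable condition on integers, so all of this is Diophantine.

Let $x\in k[t]$. Choose $n$ and $s$, put $w=x(t^Q+t)$, and choose $n'$. The polynomial $H$ is squarefree, so (b) can be met by taking $s'$ large. Since $x^{Q'}=x(t^{Q'})$, the polynomial $H$ divides $x^{Q'}-w$, and (c) holds.

Conversely, assume (a)--(c), and let $v$ be the place given by (b). Then $x$ is regular at all points of degree $d$, so $w\equiv x(t^{Q'})\equiv x(t^Q+t)$ modulo $v$. The difference $w-x(t^Q+t)$ has height less than $d$, so it is zero. Suppose that $x$ has a finite pole $\theta$. Then $\theta\in\F_Q$ by (a), and $\theta\ne0$ by $\Int(x,1)$. The equation $\gamma^Q+\gamma=\theta$ has $Q$ solutions in $\F_{Q^2}$, and at most one of them lies in $\F_Q$. Hence $w$ has a pole at some $\gamma\in\F_{Q^2}\setminus\F_Q$. This contradicts $\Int(w,2s)$ and proves the claim.

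Finally, a basis $\omega_1,\dots,\omega_r$ of $K/F$ gives a Diophantine partial surjection $k[t]^{r+1}\dashrightarrow K$, namely $(a_0,\dots,a_r)\mapsto\sum_{i\ge1}a_i\omega_i/a_0$. We conclude by (K1) and Lemma \ref{LemmaTransfer}(i). \qed

\section{Finitely generated domains}

\subsection{Setup}\label{SecSetup}
Finite rings trivially have the DPRM property, so let $A$ be an infinite finitely generated domain with fraction field $K$.

In characteristic $0$, put $O=\Z$ and choose algebraically independent $t_1,\dots,t_m\in A$ such that $A\otimes\Q$ is finite over $\Q[t_1,\dots,t_m]$. By Lemma \ref{LemmaTransfer}(ii) we may assume that $A$ contains $\sqrt{-1}$ and units $u_j$ with $u_j+u_j^{-1}=t_j$.

In characteristic $p$, choose a separating transcendence basis $t_0,\dots,t_m\in A$ of $K/\F_p$ such that $A$ is finite over $\F_p[t_0,\dots,t_m]$, and put $O=\F_p[t_0]$. To obtain one, take a Noether normalization $(s_i)$ and a separating basis $(x_i)$ in $A$, and put $t_i=s_i^{p^e}+x_i$. Then $dt_i=dx_i$. There is a constant $C$ such that any valuation $w$ with $\mu=\min_iw(s_i)<0$ has $w(x_i)\ge C\mu$ for all $i$. If $p^e>C$, then $w(t_i)<0$ for some $i$. So the $s_i$ are integral over $\F_p[t_0,\dots,t_m]$.

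In both cases we may assume that $A$ is normal, by Lemma \ref{LemmaTransfer}(ii). Write $\mathbf t=(t_1,\dots,t_m)$ and
\[
E=\operatorname{Frac}O,\qquad R=E[\mathbf t],\qquad A_E=A\otimes_OE,\qquad r=[K:E(\mathbf t)].
\]
Fix $d\in O\setminus\{0\}$ such that $A[1/d]$ is integral over $O[1/d][\mathbf t]$, and fix distinct $c_1,\dots,c_r\in O$. For $x\in A$ let $\chi_x\in O[1/d][\mathbf t][X]$ be the characteristic polynomial of $x$ over $E(\mathbf t)$. It is determined by the $r$ values $\chi_x(c_i)=\pm\Nm(x-c_i)$.

Let $\Vcal$ be the finite set of valuations of $K$ extending one of the valuations $-\deg_{t_j}$ of $E(\mathbf t)$, for $1\le j\le m$. Considering the conjugates of $x\in A$, we see that for $n\ge0$,
\begin{equation}\label{EqnDeg}
v(x)\ge-n\text{ for all }v\in\Vcal\quad\Longrightarrow\quad\deg_{t_j}\chi_x\le rn\text{ for }1\le j\le m.
\end{equation}
For $n=0$ the conclusion says that $x$ is algebraic over $E$.

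\subsection{Defining the constants}

\begin{proposition}\label{PropO}
$O$ is Diophantine in $A$.
\end{proposition}
\begin{proof}
The residue fields of the $v\in\Vcal$ are finitely generated over $E$. So there is a finite Galois extension $E_1/E$ containing a copy of the separable closure of $E$ in each of them. Choose a prime $\mathfrak l$ of $O$ that splits completely in $E_1$. Choose $a\in O$ such that $X^2-aX+1$ is irreducible modulo $\mathfrak l$; one can lift the trace of a generator of the norm-one group of the quadratic extension of $O/\mathfrak l$. We also arrange that $|a|>2$ or $\deg a>0$, so that a root $\eta$ of this polynomial is not a root of unity. The polynomial has no root in $E_1$, hence none in the residue field of any $v\in\Vcal$.

Consider the Diophantine set
\[
P=\{y\in A\setminus\{0\}:x^2-axy+y^2=1\text{ for some }x\in A\}.
\]
The quadratic form is anisotropic over each residue field. So $v(y)\ge0$ for $y\in P$ and $v\in\Vcal$, and the elements of $P$ are algebraic over $E$. Write $\eta^n=x_n-y_n\eta$ with $x_n,y_n\in O$. Then $y_n\in P$ for $n\ge1$. Every nonzero $b\in O$ divides some such $y_n$, because $\eta$ is a unit in the finite ring $O[\eta]/(b)$.

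Let $E'$ be the algebraic closure of $E$ in $K$, a global field, and let $A_0=A\cap E'$. We claim that $x\in A$ lies in $A_0$ if and only if each $x-c_i$ is zero or divides an element of $P$. The condition is necessary, since a nonzero element of $A_0$ divides a nonzero element of $O$. If it holds, then each $\Nm(x-c_i)$ is zero or a unit of $R$, so $\chi_x\in E[X]$. This proves the claim.

Thus $A_0$ is Diophantine in $A$. It has fraction field $E'$, it contains the integral closure of $O$ in $E'$, and it is integral over $O[1/d]$. In characteristic $p$, the ring $O$ is Diophantine in $E'$ by Theorem \ref{ThmGlobal}. In characteristic $0$, the ring of integers of $E'$ is cut out of $A_0$ by integrality at the primes above $d$, and we apply (K3) and (K2).
\end{proof}

By (K1), every listable relation on $O$ is now Diophantine over $A$.

\subsection{A criterion}

\begin{lemma}\label{LemmaCrit}
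Let $\mathcal B\subseteq O^e\times A$ be a Diophantine set which projects onto $A$. Suppose that from $\lambda\in O^e$ one can compute a finite set of monic polynomials in $R[X]$ that contains $\chi_x$ whenever $(\lambda,x)\in\mathcal B$. Then $A$ has the DPRM property.
\end{lemma}
\begin{proof}
Using resultants, compute from $\lambda$ a monic polynomial in $R[X]$ whose roots are the nonzero differences of roots of the given polynomials. Let $g\in R\setminus\{0\}$ be its constant term. If $(\lambda,x),(\lambda,x')\in\mathcal B$ and $x\ne x'$, then $x-x'$ divides $g$ in $A_E$. Compute $\mathbf z=\mathbf z(\lambda)\in O^m$ with $g(\mathbf z)\ne0$.

Let $\omega_1,\dots,\omega_s\in A$ generate $A_E$ as an $R$-module. Consider the Diophantine relation between $(\lambda,b,a_1,\dots,a_s)\in O^{e+1+s}$ and $x\in A$ given by
\[
(\lambda,x)\in\mathcal B,\qquad b\ne0,\qquad bx-\sum_ia_i\omega_i\in\sum_j(t_j-z_j)A.
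\]
Every $x$ occurs: write $x=\sum f_i\omega_i$ with $f_i\in R$, let $b$ clear the denominators of the $f_i$, and take $a_i=bf_i(\mathbf z)$. Suppose that $x\ne x'$ correspond to the same tuple, and let $\mfrak\subseteq R$ be the maximal ideal of $\mathbf z$. Then $x-x'\in\mfrak A_E$, so $g\in\mfrak A_E\cap R=\mfrak$, a contradiction. The relation is therefore the graph of a partial surjection, and Lemma \ref{LemmaTransfer}(i) applies.
\end{proof}

\subsection{Proof of Theorem \ref{ThmDomains} in characteristic $p$}
By symmetry, Proposition \ref{PropO} shows that each $\F_p[t_j]$ is Diophantine in $A$. For $f\in O$, the element $f(t_j)$ is the only element of $\F_p[t_j]$ congruent to $f(t_0)$ modulo $(t_j-t_0)A$. This is because the latter ideal contracts to $(t_j-t_0)$ in $\F_p[t_0,\dots,t_m]$. Hence, for $q=p^s$ with $s\ge1$, the element
\[
G_q=\prod_{j=0}^m(t_j^q-t_j)
\]
is a Diophantine function of $t_0^q\in O$.

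Let $\partial_j$ be the derivation of $K$ extending $\partial/\partial t_j$, and put
\[
D=\prod_{j=0}^m(-\partial_j^{p-1}),\qquad\Lambda=\{a\in K:Da=a^p\}.
\]
Thus $a\in\Lambda$ when $a\,dt_0\wedge\dots\wedge dt_m$ is fixed by the Cartier operator. Each $a\in K$ is uniquely of the form $\sum_\alpha t^\alpha a_\alpha^p$ with $\alpha\in\{0,\dots,p-1\}^{m+1}$, and then $Da=a_{(p-1,\dots,p-1)}^p$. So $\Lambda$ is a Diophantine $\F_p$-subspace of $K$.

\begin{lemma}\label{LemmaLog}
{\rm(i)} There is an integer $C$ such that, if $y\in A\cap G_q\Lambda$, then $\Nm(y)\in\F_p[t_0,\dots,t_m]$ has degree at most $r(q+C)$ in each variable.

{\rm(ii)} Each nonzero $z\in A$ divides a nonzero element of $A\cap G_q\Lambda$, for all large $q$.
\end{lemma}
\begin{proof}
(i) Let $v$ extend $-\deg_{t_j}$, where $0\le j\le m$. Its valuation ring is a localization of a finitely generated $\F_p$-algebra. So each $\partial_i$ lowers $v$ by a bounded amount, and $v(Da)\ge v(a)-C$ for all $a$, with $C\ge0$ independent of $v$. For nonzero $a\in\Lambda$ this reads $p\,v(a)\ge v(a)-C$, so $v(a)\ge-C$. Hence $v(y)\ge-q-C$, which gives (i).

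(ii) In one variable, $-\partial^{p-1}(t-\beta)^{-1}=(t-\beta)^{-p}$. Summing over roots, we find that $\Lambda$ contains the products $\prod_j\pi_j'(t_j)/\pi_j(t_j)$, where the $\pi_j$ are monic irreducible polynomials over $\F_p$ of degree dividing $s$. These products are linearly independent, and there are at least $(q/s)^{m+1}$ of them. After multiplication by $G_q$ they lie in the space $U$ of polynomials of degree less than $q$ in each of $t_0,\dots,t_m$.

The element $z$ divides a nonzero polynomial $f\in\F_p[t_0,\dots,t_m]$, say of total degree $\delta$. For $q>\delta$, the multiples of $f$ in $U$ have codimension at most
\[
q^{m+1}-(q-\delta)^{m+1}\le(m+1)\delta q^m .
\]
For large $q$ this is less than $(q/s)^{m+1}$, so some nonzero multiple of $f$ lies in $G_q\Lambda$.
\end{proof}

Let $\mathcal B$ be the set of pairs $(t_0^q,x)$ such that each $x-c_i$ is zero or divides a nonzero element of $A\cap G_q\Lambda$. It is Diophantine, and it projects onto $A$ by (ii). By (i), each $\chi_x(c_i)$ is a polynomial over $\F_p$ of degree at most $r(q+C)$ in each variable. So $\chi_x$ lies in a finite set computable from $q$, and Lemma \ref{LemmaCrit} applies. \qed

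\subsection{A local-global principle}
Write $H^i(L)=H^i(L,\Z/2)$. The \emph{dimension} of a field is its absolute transcendence degree, increased by $1$ in characteristic $0$. We use the following results; see also \cite[Sections 2 and 3]{DP}, where they are combined in a similar way. Here $V$ is a finite field of odd characteristic, or the henselized valuation ring of a number field at a place of odd residue characteristic.
\begin{itemize}
\item[(H1)] Let $L$ be finitely generated of characteristic $0$ and dimension $n$, with field of constants $L_0$. A nonzero class in $H^{n+1}(L)$ stays nonzero over $LL_{0,\mathfrak v}$ for some place $\mathfrak v$ of $L_0$, where $L_{0,\mathfrak v}$ is the algebraic closure of $L_0$ in its completion \cite[Theorem 0.4]{Jan}.
\item[(H2)] Let $X$ be a regular integral proper flat $V$-scheme of dimension $n\ge1$, with function field $L$. A nonzero class in $H^{n+1}(L)$ stays nonzero over the henselization of $L$ at some point of codimension $1$ \cite[Theorem 8.1]{KS}.
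\item[(H3)] A finitely generated extension of $\operatorname{Frac}V$ has an extension of odd degree which is the function field of a regular integral proper flat $V$-scheme (Gabber, \cite[Expos\'e X]{ILO}).
\item[(H4)] In characteristic different from $2$, the Pfister form $\langle\!\langle a_1,\dots,a_n\rangle\!\rangle=\bigotimes_i\langle1,-a_i\rangle$ is isotropic if and only if $(a_1)\cup\dots\cup(a_n)=0$. This follows from the Milnor conjecture; see \cite[Fact 3.1]{DP}.
\end{itemize}

\begin{lemma}\label{LemmaLGP}
Let $L\ni\sqrt{-1}$ be a finitely generated field of dimension $n$ and characteristic different from $2$, and let $0\ne\alpha\in H^{n+1}(L)$. In characteristic $0$, assume that $\alpha=(\epsilon)\cup\beta$ for an integer $\epsilon\equiv1\bmod8$. Then there is a valuation on $L$, with value group isomorphic to $\Z^n$ and finite residue field of odd characteristic, over whose henselization $\alpha$ is nonzero.
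\end{lemma}
\begin{proof}
We use induction on $n$; for $n=0$ take the trivial valuation. Let $n\ge1$. In characteristic $0$, apply (H1). The place $\mathfrak v$ is not real since $\sqrt{-1}\in L$. It is not complex since $L\overline\Q$ has cohomological dimension $n-1$. It is not dyadic since $\epsilon$ would then be a square.

Restriction to an extension of odd degree is injective. So in any characteristic, (H3) and (H2) give a discrete valuation on an algebraic extension of $L$, over whose henselization $\alpha$ is nonzero. Its restriction $w_1$ to $L$ is a prime divisor: it is discrete, and its residue field $L_1$ is finitely generated of dimension $n-1$. Also $\operatorname{char}L_1\ne2$, and $\alpha$ is nonzero over the henselization at $w_1$.

Since $L_1$ has $2$-cohomological dimension $n$, we have $H^{n+1}(L_1)=0$. Hence the residue $\partial\alpha\in H^n(L_1)$ is nonzero. In residue characteristic $0$ it equals $(\epsilon)\cup\partial\beta$. Induction gives a valuation $w_2$ on $L_1$; let $w$ be the composite of $w_1$ and $w_2$. The henselization of $L$ at $w$ is unramified for $w_1$, with residue field the henselization of $L_1$ at $w_2$. So $\alpha$ still has nonzero residue over it.
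\end{proof}

\subsection{Bounding poles in characteristic zero}
Assume now that $A$ has characteristic $0$. Let $T_n\in\Z[X]$ be defined by $T_n(u+u^{-1})=u^n+u^{-n}$. For $n\ge1$ it is monic of degree $n$ with distinct roots. Put $g_n=\prod_{j=1}^mT_n(t_j)$.

\begin{lemma}\label{LemmaCheb}
The functions $n\mapsto T_n(t_j)$ are Diophantine over $A$.
\end{lemma}
\begin{proof}
Put $u=u_j$. As $(u-1)^2=u(t_j-2)$, the element $u-1$ lies in a prime of height one of the normal ring $A_E$. Let $w$ be the associated valuation, and let $U_i=\{z\in A^\times:w(z-1)\ge i\}$ for $i\ge1$. The only element of $U_1$ algebraic over $\Q$ is $1$. So by \eqref{EqnDeg}, the valuations in $\Vcal$ embed $U_1$ in a free abelian group of finite rank. Each $U_i/U_{i+1}$ is torsion-free, because $w$ has residue characteristic $0$. Hence the chain stabilizes, and $U_e=\bigcap_iU_i=\{1\}$ for some $e$. It follows that $u^n$ is the only unit of $A$ congruent to $\sum_{i<e}\binom ni(u-1)^i$ modulo $(u-1)^e$.
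\end{proof}

\begin{proposition}\label{PropW}
For each $v\in\Vcal$ there are a Diophantine set $W_v\subseteq K$ contained in $\Ocal_v$ and an integer $n_v\ge1$ with the following property. If $x\in K$ is integral over $\Z[\mathbf t]$, then $x/g_n\in W_v$ for all large multiples $n$ of $n_v$.
\end{proposition}
\begin{proof}
\emph{The set.} Refine $v$ to a valuation $v_0$ with value group $\Z^m$ whose residue field is a number field $E_0$. Choose $a_1,\dots,a_m\in K$ whose values form a basis of $\Z^m$. They form a transcendence basis of $K/\Q$. Choose an odd prime $\ell$ that splits completely in $E_0$, and an integer $\epsilon\equiv1\bmod8$ that is not a square modulo $\ell$. Write
\[
\varphi=\langle\!\langle\epsilon,\ell,a_1,\dots,a_m\rangle\!\rangle=\langle1\rangle\perp\varphi',\qquad
W_v=\{x\in K:(\epsilon\ell x)^2+\varphi'(\mathbf z)=-\epsilon\text{ for some }\mathbf z\}.
\]
The form $\langle\!\langle\epsilon,\ell\rangle\!\rangle$ is anisotropic over $\Q_\ell$, hence over $E_0$. The values $v_0(a_i)$ are independent modulo $2$. So $v_0$ of a value of the diagonal form $\varphi$ is the minimum of $v_0$ on its terms. Thus $\varphi$ is anisotropic over $K$, and $W_v\subseteq\Ocal_{v_0}\subseteq\Ocal_v$.

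\emph{The integer.} For each $j$ fix a nontrivial relation
\begin{equation}\label{EqnRel}
\sum_\mu b_{j\mu}\,\mathbf a^\mu f_{j\mu}(t_j)=0,
\end{equation}
where the $\mathbf a^\mu$ are distinct monomials in the $a_i$, the $b_{j\mu}$ are nonzero integers, and the $f_{j\mu}\in\Z[X]$ are primitive. Consider the finitely many roots of the $f_{j\mu}$ in the fields $\overline\F_{\ell'}$, for primes $\ell'\mid\epsilon\ell$. Each has the form $u+u^{-1}$ with $u$ a root of unity. So there is $n_v$ such that $T_n$ takes the value $2$ at all these roots whenever $n_v\mid n$.

\emph{The property.} Let $x$ satisfy a monic equation over $\Z[\mathbf t]$. Let $n\ge1$ be a multiple of $n_v$ that bounds the degrees of its coefficients. Put $y=\epsilon+(\epsilon\ell x/g_n)^2$. We must show that $\varphi'$ represents $-y$, and we may assume $y\ne0$.

It suffices to show that $\varphi$ is isotropic over $L=K(\sqrt y)$. Indeed, the anisotropic form $\varphi$ then contains a scalar multiple of $\langle1,-y\rangle$. Being a Pfister form, it contains $\langle1,-y\rangle$ itself, and Witt cancellation applies \cite[Chapters VII and X]{Lam}.

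Suppose that $\varphi$ is anisotropic over $L$. By (H4) and Lemma \ref{LemmaLGP}, the class $\alpha=(\epsilon)\cup(\ell)\cup(a_1)\cup\dots\cup(a_m)$ is nonzero over the henselization $L^h$ at a valuation $w$ with value group $\Gamma\cong\Z^{m+1}$ and finite residue field of odd characteristic $\ell'$. As $-1$ is a square, the cup product is alternating. So $\epsilon,\ell,a_1,\dots,a_m$ are independent in the group of square classes of $L^h$. That group has order $2^{m+2}$, so their values generate $\Gamma/2\Gamma$. Since $w(\epsilon),w(\ell)\in\Z w(\ell')$, it follows that $\ell'\mid\epsilon\ell$ and that $w(\ell'),w(a_1),\dots,w(a_m)$ are linearly independent over $\Z$.

Suppose $w(t_j)\ge0$. The elements $b_{j\mu}\mathbf a^\mu$ in \eqref{EqnRel} have distinct values, so some $f_{j\mu}(t_j)$ is not a unit at $w$. By the choice of $n_v$, the element $T_n(t_j)$ is then a unit at $w$. If instead $w(t_j)<0$, then $w(T_n(t_j))=nw(t_j)$. Therefore
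\[
w(g_n)=n\sum_j\min\{0,w(t_j)\}\le0 .
\]
All coefficients of the equation of $x$ have value at least $w(g_n)$, so $w(x)\ge w(g_n)$. Hence
\[
y/\epsilon=1+\epsilon\ell^2(x/g_n)^2
\]
has residue $1$, and it is a square in $L^h$. Since $y$ is a square in $L$, we find that $\epsilon$ is a square in $L^h$. So $\alpha$ vanishes over $L^h$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{ThmDomains} in characteristic zero}
For $n\ge1$ let $I_n\subseteq A$ be the ideal generated by $T_{rn+1}(t_1),\dots,T_{rn+1}(t_m)$. The $\Q$-algebra $A_E/I_nA_E$ is finite-dimensional. So the set $\Phi_n$ of homomorphisms $A\to\overline\Q$ that kill $I_n$ is finite, and it can be computed from $n$. Let $\mathcal B$ be the set of $(n,M,s,x)\in\Z^3\times A$ with $n\ge1$ and $M\ne0$ such that
\begin{itemize}
\item[(a)] for some nonzero integer $b$ we have $bx/g_n\in W_v$ for all $v\in\Vcal$;
\item[(b)] $M\in(x+s)(x+s+1)A+I_n$.
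\end{itemize}
This set is Diophantine by Proposition \ref{PropO} and Lemma \ref{LemmaCheb}.

Let $x\in A$. Some nonzero integer multiple of $x$ is integral over $\Z[\mathbf t]$, so Proposition \ref{PropW} gives $n$ satisfying (a). Choose $s$ with $\phi(x)+s\notin\{0,-1\}$ for all $\phi\in\Phi_n$. Then $(x+s)(x+s+1)$ is a unit in $A_E/I_nA_E$, and (b) holds for some $M$. Thus $\mathcal B$ projects onto $A$.

Now let $(n,M,s,x)\in\mathcal B$. By (a) and \eqref{EqnDeg}, $\deg_{t_j}\chi_x\le rn$ for each $j$. For $\phi\in\Phi_n$, the ring $\phi(A)$ lies in a number field and is integral over $\Z[1/d]$. By (b), both $\phi(x)+s$ and $\phi(x)+s+1$ are $S$-units of this field, where $S$ consists of the infinite places and those dividing $dM$. The equation $\xi'-\xi=1$ has finitely many solutions in $S$-units, and they can be computed from the field and $S$ \cite[Chapter 4]{EG}. So all the $\phi(x)$ lie in a finite set computable from $(n,M,s)$.

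Let $\zeta$ be an $m$-tuple of roots of $T_{rn+1}$. Extend $\mathbf t\mapsto\zeta$ to the integral closure of $R$ in a normal closure of $K/E(\mathbf t)$. This shows that every root of $\chi_x(\zeta,X)$ has the form $\phi(x)$ with $\phi\in\Phi_n$. So $\chi_x(\zeta,X)$ lies in a computable finite set. The points $\zeta$ form a grid of side $rn+1$, so these specializations determine $\chi_x$ by interpolation. Hence $\chi_x$ lies in a finite set computable from $(n,M,s)$, and Lemma \ref{LemmaCrit} applies. \qed

\section{Finitely generated rings and applications}

\subsection{Proof of Theorem \ref{ThmRings}}
Theorem \ref{ThmPas} shows that (i) implies (ii), and clearly (ii) implies (iii). The main theorem of \cite{AKNS} states that (iii) and (iv) are equivalent.

Assume (iv). A prime of $A$ is maximal exactly when its quotient is finite. Fix $\pfrak_0\in\Spec^\circ A$ and put $B=A/\pfrak_0$, which has the DPRM property by Theorem \ref{ThmDomains}. Call an ideal $I$ \emph{accessible} if there is a partial surjection $B^e\dashrightarrow A/I$ which is Diophantine over $A$. By Lemma \ref{LemmaTransfer}(i), it suffices to show that $0$ is accessible.

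The ideal $\pfrak_0$ is accessible, and so is each maximal ideal. An ideal containing an accessible one is accessible. If $I$ and $J$ are accessible, so is $I\cap J$, because a class modulo $I\cap J$ is determined by its classes modulo $I$ and $J$.

Let $\pfrak\subseteq\qfrak$ be non-maximal primes with $\qfrak$ accessible. As $A/\qfrak$ is infinite, there is a computable surjection of sets $A/\qfrak\to A/\pfrak$. Its graph pulls back to a listable subset of $(A/\pfrak)^2$, which is Diophantine by Theorem \ref{ThmDomains}. So $\pfrak$ is accessible.

Thus each of the finitely many irreducible components of $\Spec^\circ A$ consists entirely of accessible primes or entirely of inaccessible ones. By connectedness all primes are accessible. Hence so is $N$, the intersection of the minimal primes.

Next let $J\subseteq I$ be ideals with $I^2+pI\subseteq J$ for some prime number $p$, and suppose that $I$ is accessible. The classes of $x^p$ and $px$ modulo $J$ depend only on the class of $x$ modulo $I$. Let $z_1,\dots,z_s$ generate $A$. Frobenius is a ring homomorphism on $A/pA$, so every element of $A$ has the form
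\[
py+\sum_{\alpha\in\{0,\dots,p-1\}^s}z^\alpha x_\alpha^p .
\]
This expression defines a Diophantine surjection $(A/I)^{p^s+1}\to A/J$. So $J$ is accessible.

Finally, write $d=p_1\cdots p_l$ with the $p_j$ prime. For $i\ge1$, the chain of ideals $p_1\cdots p_jN^i+N^{i+1}$, with $0\le j\le l$, descends from $N^i$ to $N^{i+1}$ by steps of the type just treated. As $N$ is nilpotent, $0$ is accessible. \qed

\subsection{Applications}

\begin{corollary}
Let $A$ be a ring satisfying the conditions of Theorem \ref{ThmRings}, or a global function field. For each $n$, a single p.e.\ formula with one parameter defines all the Diophantine subsets of $A^n$.
\end{corollary}
\begin{proof}
The relation $\ne$ is listable, hence Diophantine. Apply \cite[Theorem 4.6]{Pas}.
\end{proof}

In particular, the conjecture of \cite[Section 5.4]{Pas} on the number of existential quantifiers fails for every global function field. We also obtain a version of \cite[Propositions 4.12 and 4.14]{Pas} in every dimension.

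\begin{corollary}\label{CoroFields}
Let $A$ be a finitely generated domain with fraction field $K$. Then $K$ has the DPRM property if and only if $A$ is Diophantine in $K$.
\end{corollary}
\begin{proof}
The subset $A\subseteq K$ is listable, which gives one implication. For the other, use Theorem \ref{ThmDomains} and Lemma \ref{LemmaTransfer}(i) with $(a,b)\mapsto a/b$.
\end{proof}

\subsection{Final questions}\label{SecFinal}
Theorem \ref{ThmRings} completes the case of rings, but the following remains.

\begin{question}
Does every finitely generated field have the DPRM property?
\end{question}

For number fields a positive answer follows from the $abc$ conjecture \cite{BB2}. Our methods do not reach $\Q(t)$ or $\F_p(s,t)$. Section \ref{SecGlobal} uses that every nonzero polynomial in $\F_p[t]$ has its roots among those of some $t^q-t$, and we have no substitute for this in higher dimension. By Corollary \ref{CoroFields}, what is missing is precisely a Diophantine definition of $\Z[t]$ in $\Q(t)$, respectively of $\F_p[s,t]$ in $\F_p(s,t)$.

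\end{document}
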